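\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\de}{\mathrm d}
\newcommand{\init}{\mathrm{in}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norma}[1]{\lVert#1\rVert}
\numberwithin{equation}{section}
\newtheorem{defin}{Definition}[section]
\newtheorem{theorem}[defin]{Theorem}
\newtheorem{lemma}[defin]{Lemma}
\newtheorem{proposition}[defin]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[defin]{Remark}

\title[Elastic swimmers with localized actuation]{Elastic filaments in viscous fluids:\\ global controllability in arbitrary time\\ with localized actuation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the planar motion of an inextensible elastic filament in a viscous fluid, with drag given by resistive force theory. The control is the preferred curvature. It acts on an arbitrarily short interval, and the rest of the filament is passive. We prove that the filament can be steered exactly from any state of finite bending energy to any straight state, with prescribed position and orientation, in any positive time. The proof composes elementary maneuvers. Bumps travelling along the active interval supply the force and the torque needed to tow the passive parts. A Lyapunov functional shows that towing straightens every initial shape, at an exponential rate proportional to the speed.
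\end{abstract}
\maketitle

{\small
\noindent{\bf Keywords:} micro-swimmers, elastohydrodynamics, resistive force theory, small-time global controllability, fourth order parabolic equations.

\smallskip
\noindent{\bf 2020 Mathematics Subject Classification:} Primary 93B05; Secondary 76Z10, 74F10, 93C20.
}

\tableofcontents

\section{Introduction}

This paper concerns the controllability of a slender elastic swimmer at zero Reynolds number, most of whose body is passive. The standard model for such a body goes back to Machin \cite{Machin}. It couples an inextensible Euler--Bernoulli rod with the resistive force theory of Gray and Hancock \cite{GH}, and it leads to a nonlinear, nonlocal parabolic equation of fourth order.

Controllability is well understood when the entire shape can be prescribed, because the only unknown is then a rigid motion. We mention \cite{ADGZ} for chains of rigid links, \cite{LM} for bodies in Stokes flow, and the work of Dal Maso, DeSimone, and Morandotti \cite{DDM} for continuous filaments. If only a part of the body is actuated, the shape of the other parts is an infinite-dimensional unknown which has to be controlled as well.

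For elastic swimmers the available results concern finitely many rigid links joined by springs. Local controllability under a magnetic field is studied in \cite{GP,Moreau,PBG}. For three links whose rest angles are the controls, local controllability is proved in \cite{AZN}, and a global result for a three-link swimmer with odd elasticity is in \cite{ANZ}. For the continuous equation, Mori and Ohm \cite{MO} established well-posedness and analyzed the swimming produced by a given preferred curvature. The theory is developed further in \cite{AO}, and global weak solutions are obtained as limits of link models in \cite{ALLM}. To our knowledge, the controllability of the continuous equation by a localized actuation has remained open, even near a straight state and in large time.

Our main result, Theorem \ref{main}, solves this problem for all equilibrium targets. Let the preferred curvature be a control supported in an arbitrary nonempty open set $\omega$. Then every state of finite bending energy can be driven exactly to every straight state. The time can be arbitrarily short, and neither the initial energy nor the displacement has to be small.

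The guiding idea comes from \cite{DDM}. There a bump travelling along the body generates a net thrust, symmetry confines the thrust to the axis, and general motions are assembled from maneuvers which pass through straight states. In that setting straightening is a purely kinematic operation. Here it is the main difficulty, and we use the thrust of the bumps to perform it.

The first problem is to turn a short active piece into a motor which can follow a given path under a given load. We show in Proposition \ref{realize} that this can be done exactly, under a mild condition on the shape of the piece. The proof uses short travelling bumps and Chow's theorem. Since the straight shape violates the condition, we leave it and come back to it, in the spirit of Coron's return method \cite{Coron}.

The second problem is to straighten a passive tail quickly by moving one of its ends. Theorem \ref{towing} states that a tail towed at speed $U$ becomes straight at the exponential rate $cU$, whatever its initial shape. It rests on an exact identity for the sum of the bending energy and of the potential energy of a hanging chain. The small curvature left after towing is removed by the moment method \cite{FR,CMV}.

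As in the works on the continuous equation quoted above, self-contact is not part of the model. In particular, unlike \cite{DDM}, we do not require the curves to be embedded. We do not treat targets which are not equilibria.

\section{Mathematical statement of the problem}

Primes denote derivatives in the arc length $s$, dots denote derivatives in time, and $\norma\cdot$ is the $L^2$ norm in $s$. We write $L^2(H)$ for $L^2(t_0,t_1;H)$ when the time interval is clear. The rotation by $\pi/2$ is denoted by $J$, and $a\times b:=Ja\cdot b$.

A \emph{state} on an interval $I$ is a curve $\chi\in H^2(I;\R^2)$ with $|\chi'|=1$. We set
\[
\tau:=\chi'=(\cos\vartheta,\sin\vartheta),\qquad \nu:=J\tau,\qquad \kappa:=\vartheta'.
\]
A \emph{motion} is a family of states $\chi(\cdot,t)$, $t\in[t_0,t_1]$, such that
\[
\vartheta\in C^0([t_0,t_1];H^1(I)),\qquad \dot\chi\in L^2(L^2(I)).
\]
We write $\dot\chi=u\tau+v\nu$. The units are chosen so that the bending stiffness and the normal drag coefficient are equal to $1$. The viscous force per unit length is then $-K\dot\chi$, where
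\begin{equation}\label{K}
K:=\mu\,\tau\otimes\tau+\nu\otimes\nu,\qquad 0<\mu<1.
\end{equation}
Given a preferred curvature $\kappa_0\in L^2(L^2(I))$, the internal force $n$ and the bending moment $m$ belong to $L^2(H^1(I))$ and satisfy
\begin{equation}\label{rod}
n'=K\dot\chi,\qquad m'=-n\cdot\nu,\qquad m=\kappa-\kappa_0 .
\end{equation}
At a \emph{free end} we require $n=0$ and $m=0$.

The swimmer is described by the \emph{free problem}, in which $I=(0,L)$ and both ends are free. As a tool we also use the \emph{clamped problem}, in which $I=(0,\ell)$, the end $s=\ell$ is free, and
\begin{equation}\label{clamp}
\chi(0,t)=x(t),\qquad \vartheta(0,t)=\varphi(t)
\end{equation}
for given Lipschitz functions $x$ and $\varphi$.

\begin{remark}\label{balance}
For any motion on $(0,L)$, the first two equations in \eqref{rod} determine $n$ and $m$ from the conditions $n(L)=0$, $m(L)=0$. An integration by parts shows that $n(0)=0$ and $m(0)=0$ if and only if
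\begin{equation}\label{W}
W(t):=\int_0^L\big(K\dot\chi,\ \chi\times K\dot\chi\big)\,\de s=0 .
\end{equation}
This is the balance of force and torque. Thus every motion with $W=0$ solves the free problem with $\kappa_0:=\kappa-m$. Our task is to achieve in addition that $\kappa_0=0$ outside $\omega$.
\end{remark}

\section{Equations of motion}

In this section we derive an equation for the curvature and prove the existence and uniqueness statements used later. They are of a known type, see \cite{MO,AO,ALLM}. We include proofs because we need rough controls and a moving clamp.

Let $V$ be the space of all $\psi\in H^2(I)$ with $\psi=\psi'=0$ at the free ends, with norm $\norma\psi_V:=\norma{\psi''}$, so that $V\subset L^2\subset V'$. Let $H$ be the space of all $\eta\in H^1(I)$ which vanish at the free ends.

\begin{lemma}\label{kin}
For every motion (satisfying \eqref{clamp} in the clamped case) we have $\dot\kappa\in L^2(V')$. Moreover, for a.e.\ $t$, all $\psi\in V$, and all $\eta\in H$,
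\begin{align}
\langle\dot\kappa,\psi\rangle&=\int_I(v\psi''-\kappa u\psi')\,\de s+\dot x\cdot\nu(0)\,\psi'(0)-\dot\varphi\,\psi(0),\label{k1}\\
\int_I(u\eta'+\kappa v\eta)\,\de s&=-\dot x\cdot\tau(0)\,\eta(0).\label{k2}
\end{align}
The boundary terms are absent in the free case. The same conclusions hold if $\vartheta$ is merely continuous and belongs to $L^\infty(H^1)$.
\end{lemma}

\begin{proof}
Let $\delta$ denote the increment between the times $t$ and $t+h$. Let $\bar\tau,\bar\nu$ correspond to the mean of the two angles, so that $\delta\tau=2\sin(\delta\vartheta/2)\bar\nu$. If $p\in H^1(I;\R^2)$ vanishes at the free ends, then
\[
\int_I\delta\chi\cdot p'\,\de s=-\delta\chi(0)\cdot p(0)-\int_I\delta\tau\cdot p\,\de s .
\]
For $p=\eta\bar\tau$ the last integral vanishes. For $p=\psi'\bar\nu\,(\delta\vartheta/2)/\sin(\delta\vartheta/2)$ it equals $-\delta\vartheta(0)\psi(0)-\int_I\delta\kappa\,\psi\,\de s$. As $h\to0$ these two fields converge in $L^2(H^1)$ to $\eta\tau$ and $\psi'\nu$. Dividing by $h$ and passing to the limit we get \eqref{k2} and \eqref{k1}. The right-hand side of \eqref{k1} defines an element of $L^2(V')$.
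\end{proof}

For a solution of \eqref{rod} we write $n=\sigma\tau-m'\nu$, where $\sigma$ is the tension. Then $\sigma\in L^2(H)$, $m\in L^2(V)$, and
\begin{equation}\label{uv}
\mu u=\sigma'+\kappa m',\qquad v=\kappa\sigma-m''.
\end{equation}
Suppose that the problem is free, or that the clamp is at rest. Then \eqref{k2} reads
\begin{equation}\label{tension}
\int_I\big(\mu^{-1}\sigma'\eta'+\kappa^2\sigma\eta\big)\,\de s=\int_I\big(\kappa m''\eta-\mu^{-1}\kappa m'\eta'\big)\,\de s\qquad\text{for all }\eta\in H.
\end{equation}
By the Lax--Milgram lemma, $\sigma$ and $u$ are determined by $\kappa$ and $m$, are linear in $m$, and satisfy
\begin{equation}\label{sigmabound}
\norma\sigma_{H^1}+\norma u\le C\norma\kappa\,\norma m_V .
\end{equation}
Equation \eqref{k1} becomes
\begin{equation}\label{curv}
\dot\kappa+Am=N(\kappa)m\qquad\text{in }V',
\end{equation}
where $\langle Am,\psi\rangle:=\int_I m''\psi''\,\de s$ and $\langle N(\kappa)m,\psi\rangle:=\int_I\kappa(\sigma\psi''-u\psi')\,\de s$. By \eqref{sigmabound},
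\begin{equation}\label{cubic}
\norma{N(\kappa)m}_{V'}\le C\norma\kappa^2\norma m_V .
\end{equation}
Since the form in \eqref{tension} is coercive uniformly in $\kappa$, the map $N\colon L^2\to\mathcal L(V,V')$ is Lipschitz on bounded sets.

\begin{theorem}\label{wp}
Let an initial state and $T>0$ be given.
\begin{itemize}
\item[(a)] If $\kappa_0(s,t)=t\,b(s)$ with $b\in L^2(0,L)$, the free problem has a solution on $[0,T]$.
\item[(b)] If $\kappa_0\in L^2(H^2_0(0,\ell))$, and $x,\varphi$ are Lipschitz and compatible with the initial state, the clamped problem has a solution on $[0,T]$.
\item[(c)] For every $\kappa_0\in L^2(L^2(0,L))$ the free problem has at most one solution.
\end{itemize}
\end{theorem}

\begin{proof}
For (a) and (b) we use Galerkin's method. Let $(\psi_j)$ be a basis of $\{\psi\in H^1(I):\psi(0)=0\}$ and let $Y_\psi(s):=\int_0^s\psi\nu$. We look for
\[
\vartheta=\vartheta_\init+\varphi(t)-\varphi(0)+\sum_{j\le k}a_j(t)\psi_j,\qquad \chi=x(t)+\int_0^s\tau,
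\]
with $a_j(0)=0$ and
\begin{equation}\label{gal}
\int_I\big(K\dot\chi\cdot Y_{\psi_j}+(\kappa-\kappa_0)\psi_j'\big)\,\de s=0,\qquad j\le k.
\end{equation}
In case (a) the functions $x$ and $\varphi$ are also unknown, and we add the equation $W=0$. In both cases we have a system of ordinary differential equations with positive definite mass matrix.

Let $R:=\dot x+\dot\varphi J(\chi-x)$. Multiplying \eqref{gal} by $\dot a_j$ and summing, we find
\[
\int_I K\dot\chi\cdot(\dot\chi-R)\,\de s+\int_I(\kappa-\kappa_0)\dot\kappa\,\de s=0 .
\]
In case (a) the term containing $R$ vanishes, and the second integral equals $\frac12\frac{\de}{\de t}\norma m^2+\int_I mb\,\de s$. In case (b) the field $R$ is bounded, and \eqref{k1} gives
\[
\Big|\int_I\kappa_0\dot\kappa\,\de s\Big|\le C(1+\norma\kappa)\norma{\dot\chi}\,\norma{\kappa_0}_{H^2}.
\]
By Gronwall's lemma the approximations exist on $[0,T]$ and are bounded in $L^\infty(H^2)\cap H^1(L^2)$. Along a subsequence $\chi$ and $\vartheta$ converge uniformly, while $\dot\chi$ and $\kappa$ converge weakly in $L^2(L^2)$. Hence the limit satisfies \eqref{gal} for every $j$, and $W=0$ in case (a). An integration by parts gives \eqref{rod} and the conditions at the free ends.

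By \eqref{uv} and Lemma \ref{kin}, the function $m$ in case (a), and the function $\kappa$ in case (b), belong to $L^2(V)\cap H^1(V')\subset C^0([0,T];L^2)$. Thus the limit is a motion.

To prove (c), let $\chi,\tilde\chi$ be two solutions. Then $z:=\kappa-\tilde\kappa=m-\tilde m$ belongs to $L^2(V)\cap H^1(V')$ and
\[
\dot z+Az=N(\kappa)z+\big(N(\kappa)-N(\tilde\kappa)\big)\tilde m .
\]
If $\hat\kappa$ is smooth, an integration by parts in \eqref{tension} shows that $\norma{N(\hat\kappa)z}_{V'}\le C(\hat\kappa)\norma z_{C^1}$. The set of all $\kappa(\cdot,t)$ is compact in $L^2$, so it can be approximated by finitely many smooth functions. By the continuity of $N$ and by interpolation,
\[
\norma{N(\kappa)z}_{V'}\le\tfrac12\norma z_V+C\norma z
\]
uniformly in $t$. Therefore $\frac{\de}{\de t}\norma z^2\le C(1+\norma{\tilde m}_V^2)\norma z^2$, and $z=0$.

The two solutions thus have the same $\kappa,m,u,v$. Hence $\tilde\chi=Q(t)\chi+y(t)$ with rotations $Q(t)$, and $Q,y$ are of class $H^1$ by \cite[Proposition 3.1]{DDM}. The equality of $u$ and $v$ gives $\dot Q\chi+\dot y=0$. So $Q$ and $y$ are constant, and $\tilde\chi=\chi$.
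\end{proof}

\subsection{Propulsive shapes}

We now study which loads can be supplied by a piece $M=[s_1,s_2]$ of the filament whose shape is at our disposal. A \emph{shape} is an angle function $\vartheta\in H^1(M)$, and the point $\chi(s_1)$ is kept fixed. A variation $\psi\in C^\infty_c(s_1,s_2)$ of the angle produces the velocity field $Y_\psi$, with force and torque $-\Omega[\psi]$, where
\[
Y_\psi(s):=\int_{s_1}^s\psi\nu,\qquad \Omega[\psi]:=\int_M\big(KY_\psi,\ \chi\times KY_\psi\big)\,\de s\in\R^3 .
\]
To $\Lambda=(a,\varpi)\in\R^2\times\R$ we associate the rigid field $\xi:=a+\varpi J\chi$. Then $\Lambda\cdot\Omega[\psi]=\int_M KY_\psi\cdot\xi\,\de s$. Note that $\xi$ vanishes on an interval only if $\Lambda=0$.

\begin{defin}
A shape is \emph{propulsive} if the linear map
\begin{equation}\label{onto}
C_c^\infty(s_1,s_2)\ni\psi\longmapsto\big(Y_\psi(s_2),\Omega[\psi]\big)\in\R^2\times\R^3
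\end{equation}
is onto.
\end{defin}

This property does not depend on the position of $\chi(s_1)$. A straight shape is not propulsive, since in that case $Y_\psi(s_2)$ is always normal to it.

\begin{lemma}\label{criteria}
A shape is propulsive in each of the following cases:
\begin{itemize}
\item[(i)] there is an open interval $M_1\subset M$ on no subinterval of which $\kappa$ agrees a.e.\ with a continuous function;
\item[(ii)] the curve contains two segments which are not parallel.
\end{itemize}
\end{lemma}

\begin{proof}
Let $(p,\Lambda)$ be orthogonal to the range of \eqref{onto}, and let $F(s):=p+\int_s^{s_2}K\xi$. Then $\int_M\psi\,\nu\cdot F\,\de s=0$ for every $\psi$. So $F=\eta\tau$ with $\eta\in H^1(M)$. The normal component of the equation $F'=-K\xi$ is
\[
\kappa\eta=-\xi\cdot\nu .
\]
In particular, $\kappa$ is continuous on the open set where $\eta\ne0$.

In case (i) it follows that $F=0$ on $M_1$. Hence $\xi=0$ on $M_1$, so that $\Lambda=0$ and $p=0$.

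In case (ii), on each segment we have $\xi\cdot\nu=0$ and $(\xi\cdot\nu)'=\varpi$. Hence $\varpi=0$ and $a$ is parallel to both segments, which gives $\Lambda=0$. Then $F=p$ is parallel to both segments, and $p=0$.
\end{proof}

We regard $\Omega$ as an $\R^3$-valued one-form on the space of shapes. The next lemma is an infinitesimal version of the travelling bump of \cite[Section 4.1]{DDM}. The pair of variations used in the proof spans the wave $h(s)\cos(ks-t)$.

\begin{lemma}\label{bumps}
At a propulsive shape, the vectors $\de\Omega(\psi_1,\psi_2)$, with $\psi_1$ and $\psi_2$ in the kernel of \eqref{onto}, span $\R^3$.
\end{lemma}

\begin{proof}
Write $Y_i:=Y_{\psi_i}$ and $K_\vartheta:=\partial K/\partial\vartheta=(\mu-1)(\tau\otimes\nu+\nu\otimes\tau)$. The derivative of $Y_2$ in the direction $\psi_1$ is $-\int_{s_1}^s\psi_1\psi_2\tau$, which is symmetric in $\psi_1,\psi_2$. Therefore
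\begin{equation}\label{dOmega}
\begin{split}
\Lambda\cdot\de\Omega(\psi_1,\psi_2)={}&\int_MK_\vartheta(\psi_1Y_2-\psi_2Y_1)\cdot\xi\,\de s\\
&+\varpi\int_M(KY_2\cdot JY_1-KY_1\cdot JY_2)\,\de s .
\end{split}
\end{equation}
Fix $h\in C_c^\infty(s_1,s_2)$ and take $\psi_1=h\cos ks$, $\psi_2=h\sin ks$. We integrate by parts and apply the Riemann--Lebesgue lemma to $(h\nu)'\in L^2$. As $k\to\infty$ we get, uniformly in $s$,
\[
kY_1=h\nu\sin ks+o(1),\qquad kY_2=-h\nu\cos ks+o(1).
\]
Since $K_\vartheta\nu=(\mu-1)\tau$, it follows that
\begin{equation}\label{thrust}
k\,\Lambda\cdot\de\Omega(\psi_1,\psi_2)\longrightarrow(1-\mu)\int_Mh^2\,\tau\cdot\xi\,\de s .
\end{equation}
The images of $\psi_1,\psi_2$ under \eqref{onto} are $o(1/k)$. As this map is onto, we can move $\psi_1,\psi_2$ into its kernel by corrections of size $o(1/k)$ taken in a fixed finite-dimensional space. The form \eqref{dOmega} is bounded with respect to the supremum norm, so the corrections do not affect \eqref{thrust}.

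Suppose that $\Lambda\neq0$ is orthogonal to all the vectors in the statement. By \eqref{thrust} we have $\xi=\beta\nu$ on $M$ for a scalar function $\beta$. Since $\xi'=\varpi\nu$, we obtain $\beta'=\varpi$ and $\beta\kappa=0$. Thus $\beta$ is affine and not identically zero, and $\kappa=0$ a.e. This is impossible for a propulsive shape.
\end{proof}

The following proposition says that a propulsive piece can restore the balance \eqref{W} without any effect on the rest of the filament.

\begin{proposition}\label{realize}
Let $M\subset(0,L)$ and let $\bar\chi$ be a motion of the whole filament on $[t_0,t_1]$. Assume that $t\mapsto\bar\chi(s_1,t)$ and $t\mapsto\bar\vartheta(\cdot,t)|_M\in H^1(M)$ are Lipschitz, and that the latter shape is propulsive for every $t$. Then there is a motion $\chi$ such that $W=0$ a.e., $\chi=\bar\chi$ outside $M$, and $\chi=\bar\chi$ at the times $t_0$ and $t_1$.
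\end{proposition}

\begin{proof}
By compactness it is enough to prove that every $t_*\in[t_0,t_1]$ has a neighborhood such that the statement holds on each interval $[t',t'']$ contained in it.

Let $\vartheta_*$ be the shape at time $t_*$. Choose a finite-dimensional space $Q\subset C_c^\infty(s_1,s_2)$ on which \eqref{onto} is onto, and which contains three pairs from Lemma \ref{bumps} giving a basis of $\R^3$. A change $q\in Q$ of a shape $\vartheta$ leaves the end point $\chi(s_2)$ in place if
\[
\int_M\big(\tau(\vartheta+q)-\tau(\vartheta)\big)\,\de s=0 .
\]
By the implicit function theorem, for $\vartheta$ near $\vartheta_*$ the small solutions are parametrized as $q=\Xi(\vartheta,\zeta)$. Here $\zeta$ is near $0$ in $\R^d$, $d=\dim Q-2$, the map $\Xi$ is smooth, and $\Xi(\vartheta,0)=0$.

Given a small $H^1$ path $\zeta(t)$, we add $\Xi(\bar\vartheta(\cdot,t)|_M,\zeta(t))$ to the angle on $M$. This yields a motion which agrees with $\bar\chi$ outside $M$ and satisfies
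\[
W=B(t,\zeta)\dot\zeta+G(t,\zeta).
\]
The matrix $B$ is smooth in $\zeta$, and it is continuous in $(t,\zeta)$ together with its $\zeta$-derivatives. Moreover $|G|+|\partial_\zeta G|\le\gamma(t)$ with $\gamma\in L^2$.

The one-form $B(t_*,\cdot)$ is the pull-back of $\Omega$, so $B$ has rank $3$ near $(t_*,0)$. Choose vector fields $Z_1,\dots,Z_{d-3}$ which span $\ker B(t,\zeta)$ and have the regularity of $B$, and set $Z_0:=-B^\top(BB^\top)^{-1}G$. Then $W=0$ along every solution of
\begin{equation}\label{ode}
\dot\zeta=Z_0(t,\zeta)+\sum_{i=1}^{d-3}\alpha_i(t)Z_i(t,\zeta).
\end{equation}
At $t=t_*$, Cartan's formula gives $B[Z_i,Z_j]=-\de B(Z_i,Z_j)$ for $i,j\ge1$. By the choice of $Q$, the fields $Z_i(t_*,\cdot)$, $i\geq1$, and their brackets span $\R^d$ at $\zeta=0$.

We use Chow's theorem in the form given by its standard proof \cite[Section 3.2]{ABB}. There are piecewise constant controls $\alpha^z$ on a fixed partition of $[0,1]$, depending continuously on $z$ in a closed ball of $\R^d$, with the following properties. The trajectories of
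\[
\dot\zeta=\sum_{i\ge1}\alpha_i^zZ_i(t_*,\zeta),\qquad\zeta(0)=0,
\]
stay in a prescribed neighborhood of $0$, and $z\mapsto\zeta(1)$ is a diffeomorphism onto a neighborhood of $0$.

We now solve \eqref{ode} on $[t',t'']$ with $\zeta(t')=0$ and
\[
\alpha(t)=\frac1{t''-t'}\,\alpha^z\Big(\frac{t-t'}{t''-t'}\Big).
\]
As $t',t''\to t_*$ we have $\int_{t'}^{t''}\gamma\,\de t\to0$. By Gronwall's lemma the solution exists for $t',t''$ close to $t_*$, and the continuous map $z\mapsto\zeta(t'')$ converges uniformly to the diffeomorphism above. Brouwer's theorem then provides $z$ such that $\zeta(t'')=0$.
\end{proof}

\section{Controllability}

When $\kappa_0=0$, the equilibria of the free problem are exactly the straight states. We prove that each of them can be reached from every state in every time.

\begin{theorem}\label{main}
Let $\omega\subset(0,L)$ be a nonempty open set and let $T>0$. Let $\chi_\init$ be any state on $(0,L)$ and let $\chi_\fin$ be any straight state. Then there exists $\kappa_0\in L^2((0,L)\times(0,T))$, vanishing for $s\notin\omega$, such that the free problem with $\chi(\cdot,0)=\chi_\init$ has a unique solution on $[0,T]$, and this solution satisfies $\chi(\cdot,T)=\chi_\fin$.
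\end{theorem}

\begin{proof}
Uniqueness is Theorem \ref{wp}(c). We construct the solution from two elementary maneuvers, Proposition \ref{straighten} and Lemma \ref{train}, which are established in the subsections below. By invariance under rigid motions we may assume that $\chi_\fin(s)=se_1$.

Fix $M=[s_1,s_2]\subset\omega$ with $s_1<s_2$, and two disjoint open intervals $M_1,M_2\subset M$. Let $b$ be a function which vanishes outside $M_1$ and which, in $M_1$, is bounded and monotone with a dense set of jumps. Let $\vartheta^*\in C_c^\infty(M_2)$ be the angle function of Lemma \ref{train}.

We call $[0,s_1]$ and $[s_2,L]$ the left and the right \emph{tail}. Each of them meets $\omega$ in a set with nonempty interior. We regard them as filaments clamped to $M$, reversing the arc length on the left one. A motion of the whole filament is \emph{admissible} if its restriction to each tail solves the clamped problem with a preferred curvature which vanishes outside $\omega$.

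An admissible motion with $W=0$ solves the free problem with a control which vanishes outside $\omega$. Indeed, by Remark \ref{balance} its internal force and moment vanish at both ends. They therefore coincide on each tail with those of the clamped problem.

\smallskip
\emph{Step 1: reaching a propulsive shape.} We solve the free problem with $\kappa_0=t\,b$, by Theorem \ref{wp}(a). We stop at a time $t_1\in(0,T)$ for which $m(\cdot,t_1)\in H^2$. Then $\kappa(\cdot,t_1)=m(\cdot,t_1)+t_1b$ satisfies condition (i) of Lemma \ref{criteria}.

We divide $[t_1,T]$ into five equal intervals, one for each of the remaining steps. In Steps 2--5 we construct an admissible motion $\bar\chi$, disregarding the condition $W=0$.

\smallskip
\emph{Step 2: placing the active piece on the axis.} On $M$ we interpolate the angle linearly in time between $\vartheta(\cdot,t_1)$ and $\vartheta^*$. Meanwhile we move the point $\bar\chi(s_1,t)$ with constant velocity to the $x_1$-axis. The tails follow according to Theorem \ref{wp}(b), with $\kappa_0=0$.

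Before the end of this step the curvature on $M_1$ is a positive multiple of $\kappa(\cdot,t_1)$, so the shape is propulsive by Lemma \ref{criteria}(i). The final shape $\vartheta^*$ is propulsive by Lemma \ref{criteria}(ii). Both ends of $M$ now lie on the $x_1$-axis, with tangent $e_1$.

\smallskip
\emph{Step 3: straightening the right tail.} We apply Proposition \ref{straighten} to the right tail. The piece $M$ translates rigidly with the clamp, in the direction $-e_1$. The left tail follows according to Theorem \ref{wp}(b). It may buckle, but it remains a state of finite energy.

\smallskip
\emph{Step 4: straightening the left tail.} We apply Proposition \ref{straighten}, rotated by $\pi$, to the left tail. Now $M$ translates in the direction $e_1$, and we let the right tail translate rigidly with it. A straight tail moving along its own axis has $n$ parallel to $\tau$ and $m=\kappa=0$, so it solves the clamped problem with $\kappa_0=0$.

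\smallskip
\emph{Step 5: translation.} The whole filament now has angle $\vartheta^*$, and both tails lie on the $x_1$-axis. We translate it rigidly along this axis, which is admissible for the reason just given. We stop at the position from which Step 6 ends with $\chi(0,T)=0$.

\smallskip
The motion $\bar\chi$ of Steps 2--5 satisfies the hypotheses of Proposition \ref{realize}. We obtain a motion with $W=0$ which has the same initial and final states and the same tails. It is admissible, so it solves the free problem with a control vanishing outside $\omega$.

\smallskip
\emph{Step 6: removing the bumps.} Lemma \ref{train} takes the filament to a straight state on the $x_1$-axis. The displacement in this step does not depend on the starting position, which justifies the choice made in Step 5. Hence $\chi(s,T)=se_1$.
\end{proof}

\begin{remark}
The anisotropy of the drag cannot be dispensed with. As observed in \cite{DDM}, for $\mu=1$ the force balance keeps the barycenter at rest.
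\end{remark}

\subsection{Towing}

We consider a passive filament whose clamp moves with constant velocity, in the direction opposite to its tangent. Equivalently, the filament is held in a uniform flow aligned with the clamp.

\begin{theorem}\label{towing}
There is $c>0$, depending only on $\mu$ and $\ell$, with the following property. Let $U>0$, and let $\chi$ solve the clamped problem with $\kappa_0=0$, $\dot x=-Ue_1$, and $\varphi=0$. Then
\begin{equation}\label{decay}
\norma{\kappa(\cdot,t)}^2\le\big(\norma{\kappa(\cdot,0)}^2+2U\ell^2\big)e^{-cUt}\qquad\text{for all }t\ge0 .
\end{equation}
\end{theorem}

\begin{proof}
All integrals are in $s$ over $(0,\ell)$. We set
\[
g:=1-\cos\vartheta,\qquad w:=u+U,\qquad E:=\tfrac12\int\kappa^2,\qquad P:=\mu U\int(\ell-s)g ,
\]
and we denote by $F:=\sigma(0)=n(0)\cdot e_1$ the towing force.

Since $\kappa=m\in L^2(V)\cap H^1(V')$, we may take $\psi=\kappa$ in \eqref{k1} and $\eta=\sigma$ in \eqref{k2}. Together with \eqref{uv} this gives
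\begin{equation}\label{Edot}
\dot E=-\int(\mu u^2+v^2)+UF .
\end{equation}
We need two expressions for $F$. The first comes from integrating $n'\cdot e_1=K\dot\chi\cdot e_1$, and the second from integrating $\mu u=(\sigma+\kappa^2/2)'$:
\begin{equation}\label{twoF}
F=-\int(\mu u\cos\vartheta-v\sin\vartheta),\qquad F=-\mu\int u-\tfrac12\kappa(0)^2 .
\end{equation}
Since $\int(\ell-s)\cos\vartheta=\int(\chi-x)\cdot e_1$, the first of them yields
\begin{equation}\label{Pdot}
\begin{split}
\dot P&=-\mu U\int(U+u\cos\vartheta-v\sin\vartheta)\\
&=-\mu U\int\big(U+(1-\mu)u\cos\vartheta\big)+\mu UF .
\end{split}
\end{equation}
We add \eqref{Edot} and \eqref{Pdot}, and we eliminate $F$ by the second formula in \eqref{twoF}. Using
\[
u^2+U^2+(1+\mu)Uu+(1-\mu)Uu\cos\vartheta=w^2+(1-\mu)(U^2g-Uwg),
\]
we arrive at the identity
\begin{equation}\label{identity}
\dot E+\dot P=-\int v^2-\mu\int\Big(w^2+(1-\mu)(U^2g-Uwg)\Big)-\frac{1+\mu}2\,U\kappa(0)^2 .
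\end{equation}
Since $g^2\le2g$, we have $U|w|g\le(w^2+U^2g)/\sqrt2$. Therefore
\begin{equation}\label{diss}
\dot E+\dot P\le-\frac{\mu(1-\mu)}4\,D,\qquad\text{where } D:=\int(w^2+v^2+U^2g).
\end{equation}

It remains to bound $E+P$ by $D/U$. Clearly $P\le\ell D/U$. To estimate $E$, let $\tilde n:=n-\mu U(\ell-s)e_1$. Then $\tilde n(\ell)=0$ and
\[
\tilde n'=\mu w\tau+v\nu+\mu U(e_1-\tau).
\]
Since $|\tau-e_1|^2=2g$, we get
\[
\norma{\tilde n}_{H^1}\le C\sqrt D,\qquad \norma{\tau-e_1}\le\sqrt{2D}/U .
\]
Using $\kappa(\ell)=0$, $\kappa'=-n\cdot\nu$, and $n(\ell)=0$, we find
\begin{align*}
E&=-\int s\kappa\kappa'=\int s\,n\cdot\tau'=-\int(sn)'\cdot(\tau-e_1)\\
&=-\int(s\tilde n)'\cdot(\tau-e_1)+\mu U\int(\ell-2s)g\ \le\ C\,\frac DU .
\end{align*}
By \eqref{diss} we conclude that $\dot E+\dot P\le-cU(E+P)$. Since $0\le P\le U\ell^2$, this proves \eqref{decay}.
\end{proof}

\subsection{Exact straightening}

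After towing, the curvature is as small as we wish. We remove it with the clamp at rest.

\begin{proposition}\label{straighten}
Let $\omega'\subset(0,\ell)$ be a nonempty open interval, let $T>0$, and let an initial state with $\vartheta(0)=0$ be given. Then there are $U>0$ and $\kappa_0\in L^2(H^2_0(0,\ell))$, vanishing outside $\omega'$, such that the clamped problem with
\[
x(t)=x(0)-U\min\{t,T\}e_1,\qquad\varphi=0
\]
has a solution on $[0,2T]$ with $\vartheta(\cdot,2T)=0$.
\end{proposition}

\begin{proof}
On $[0,T]$ we take $\kappa_0=0$. By Theorems \ref{wp}(b) and \ref{towing}, the norm $\norma{\kappa(\cdot,T)}$ tends to $0$ as $U\to\infty$. It is therefore enough to show that, with the clamp at rest, every sufficiently small curvature can be driven to zero in time $T$. We may assume $T\le1$, since a straight filament can stay at rest.

\smallskip
\emph{The linear equation.} We first consider $\dot\kappa+A\kappa=A\kappa_0$ on an interval $[0,S]$ with $S\le1$. The operator $A$ is that of a cantilever beam. Its eigenvalues are simple and equal to $\lambda_j=k_j^4$, where $\cos k_j\ell\cosh k_j\ell=-1$. Hence $k_j\ell=(j-\frac12)\pi+o(1)$ and
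\[
\inf_j\big(\sqrt{\lambda_{j+1}}-\sqrt{\lambda_j}\big)>0 .
\]
Under this gap condition, \cite[Theorem 2.1]{CMV} provides $q_j\in L^2(0,S)$ such that
\[
\int_0^Sq_j(t)e^{\lambda_it}\,\de t=\delta_{ij},\qquad \norma{q_j}_{L^2(0,S)}\le e^{-\lambda_jS+C\sqrt{\lambda_j}+C/S},
\]
with $C$ independent of $j$ and of $S\le1$.

The normalized eigenfunctions $f_j$ are analytic. On compact subsets of $(0,\ell)$ they have the form $\sqrt{2/\ell}\,\cos(k_js+\beta_j)+o(1)$. Fix a nonnegative $\rho\in C_c^\infty(\omega')$ which is not identically zero. Then $\rho_j:=\int_0^\ell\rho f_j^2\,\de s$ is bounded away from zero.

Let $\kappa_j$ be the Fourier coefficients of the initial curvature $\kappa_\init$. Following \cite{Lagnese}, we set
\begin{equation}\label{control}
\kappa_0(s,t):=-\rho(s)\sum_j\frac{\kappa_j}{\lambda_j\rho_j}\,q_j(t)f_j(s).
\end{equation}
For every $i$ we have $\kappa_i+\lambda_i\int_0^Se^{\lambda_it}\langle\kappa_0,f_i\rangle\,\de t=0$. Thus the solution of the linear equation vanishes at time $S$. Since $\norma{\rho f_j}_V\le C\sqrt{\lambda_j}$, summing the series gives
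\[
\norma{\kappa_\init}+\norma{\kappa_0}_{L^2(V)}\le R:=e^{C/S}\norma{\kappa_\init}.
\]

\smallskip
\emph{The nonlinear error.} Let $\chi$ be a solution of the clamped problem with the control \eqref{control}, given by Theorem \ref{wp}(b). Define the continuous function
\[
y(t):=\sup_{r\le t}\norma{\kappa(\cdot,r)}+\norma\kappa_{L^2(0,t;V)} .
\]
The energy estimate for \eqref{curv}, together with \eqref{cubic}, gives $y\le CR+Cy^2(y+R)$, with $C$ independent of $S$. If $R$ is smaller than a constant $R_0$, a continuity argument yields $y\le CR$. By \eqref{uv} and \eqref{sigmabound} we also have $\norma{\dot\chi}_{L^2(L^2)}\le CR$.

The difference between $\kappa$ and the solution of the linear equation has zero initial value and right-hand side $N(\kappa)m$. Hence $\norma{\kappa(\cdot,S)}\le CR^3$. Enlarging the constant in the definition of $R$, we may assume that
\begin{equation}\label{step}
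\norma{\kappa(\cdot,S)}\le R^3,\qquad R=e^{C_1/S}\norma{\kappa_\init},\qquad\text{whenever }R\le R_0 .
\end{equation}

\smallskip
\emph{Iteration.} As in \cite{ACU}, we repeat this construction on consecutive intervals, here of lengths $S_k=2^{-k}T$, $k\ge1$. Let $\eps_k$ be the norm of the curvature at the beginning of the $k$-th interval, and let $a_k:=e^{3C_1/S_k}\eps_k$. On that interval $R\le a_k$. If $a_k\le R_0$, then \eqref{step} gives
\[
a_{k+1}=e^{6C_1/S_k}\eps_{k+1}\le e^{9C_1/S_k}\eps_k^3=a_k^3 .
\]
Thus, if $a_1\le\min\{R_0,1/2\}$, all the steps can be performed and $\sum_ka_k<\infty$. The concatenated control belongs to $L^2(H^2_0)$, the velocity belongs to $L^2(L^2)$, and $\kappa$ tends to $0$ in $L^2$ at the final time. Since $\varphi=0$, the final angle is identically zero.
\end{proof}

\subsection{Removing the bumps}

The last maneuver ends at a straight shape, where Proposition \ref{realize} does not apply. As in \cite[Section 4.1]{DDM}, we cancel the lateral force and the torque by symmetry. We use the Prouhet--Thue--Morse signs
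\[
(\eps_0,\dots,\eps_7):=(1,-1,-1,1,-1,1,1,-1),
\]
which satisfy
\begin{equation}\label{prouhet}
\sum_{j=0}^7\eps_j=\sum_{j=0}^7\eps_j\,j=\sum_{j=0}^7\eps_j\,j^2=0 .
\end{equation}

\begin{lemma}\label{train}
Let $M_2\subset(0,L)$ be an open interval. There exists $\vartheta^*\in C_c^\infty(M_2)$, equal to $\pi/8$ on some interval and with $\int_0^L\sin\vartheta^*\,\de s=0$, which has the following property. For every $S>0$ there is a solution of the free problem on $[0,S]$ with
\[
\vartheta=(1-t/S)\vartheta^*,\qquad\chi(0,t)=x(t)e_1,
\]
and with a control vanishing outside $M_2$. The value $x(0)$ can be chosen freely, and $x(S)-x(0)$ does not depend on it.
\end{lemma}

\begin{proof}
Choose $[s_*,s_*+8l]\subset M_2$ and $h\in C_c^\infty(0,l)$ such that $h(l-r)=-h(r)$ and $h=\pi/8$ on some interval. Define
\[
\vartheta^*(s):=\sum_{j=0}^7\eps_j\,h(s-s_*-jl).
\]
Let $y(r,t)$, $r\in[0,l]$, be the curve with angle $(1-t/S)h$ and $y(0,t)=0$, and let $K_0(r,t)$ be its matrix \eqref{K}. By the symmetry of $h$ we have $y(l,t)=c(t)e_1$ for a smooth function $c$. In particular, $\int_0^L\sin\vartheta^*\,\de s=0$.

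Consider a motion as in the statement, with any smooth function $x$. Put $P_j:=\operatorname{diag}(1,\eps_j)$. On the $j$-th bump, with $r=s-s_*-jl$, we have
\[
\chi=P_j\big((x+s_*+jc)e_1+y\big),\qquad K\dot\chi=P_jK_0\big((\dot x+j\dot c)e_1+\dot y\big).
\]
Hence the contributions of this bump to $K\dot\chi\cdot e_2$ and to $\chi\times K\dot\chi$ are equal to $\eps_j$ times polynomials in $j$ of degree at most two. By \eqref{prouhet} they cancel in the sum. The remaining parts of the filament lie on the $x_1$-axis and move along it, so they contribute neither lateral force nor torque.

The condition $W=0$ thus reduces to
\[
\dot x\int_0^LKe_1\cdot e_1\,\de s+f(t)=0,
\]
where the smooth function $f$ and the coefficient of $\dot x$ do not depend on $x$. This coefficient is at least $\mu L$, so the equation determines $\dot x$.

By Remark \ref{balance} the resulting motion solves the free problem. Outside $M_2$ the internal force is parallel to $\tau=e_1$. Therefore $m=0=\kappa$ there, and $\kappa_0=0$.
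\end{proof}

\end{document}
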